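\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Wr}{\mathcal{W}}
\newcommand{\MakeSet}{\textnormal{\textsc{MakeSet}}}
\newcommand{\Union}{\textnormal{\textsc{Union}}}
\newcommand{\Member}{\textnormal{\textsc{Member}}}

\title{Tight Bounds for Merging Hash Tables with Constant Time Lookups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the mergeable hash table problem, we maintain a collection of
possibly overlapping sets under unions and membership queries. The
standard solution keeps each set in a hash table and inserts the
smaller set into the larger. With $n$ keys in total, it has constant
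query time and amortized update time $O(\lg n)$. To our knowledge, no
better update time was known for constant query time, and the only
amortized lower bound was the inverse Ackermann bound inherited from
union-find.

We show that the optimal update time for constant query time is
$\Theta(\lg n/\lg\lg n)$ in the word-RAM. More generally, we prove the
following about the update time $t_u$ and the query time $t_q$:
\begin{enumerate}
\item In the cell probe model with $w$-bit cells,
  $t_u=\Omega(\lg n/(t_q^2\lg w))$. This allows amortization, two-sided
  error and unlimited space.
\item Update time $O(\lg n/(t_q\lg\lg n))$ is achievable for all
  $t_q\le\lg^{1/2-\eps}n$, where $\eps>0$ is any constant.
\item Updates and queries can both be supported in $O(\sqrt{\lg n})$
  time.
\end{enumerate}
In particular, letting the sets overlap raises the amortized cost of
set union from inverse Ackermann to a power of $\lg n$.
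\end{abstract}

\section{Introduction}
In the mergeable hash table problem, we maintain a collection of sets
of keys. Two sets may be replaced by their union, and a query asks
whether a given key belongs to a given set. A key may belong to many
sets at once. The problem arises whenever we identify objects that each
own a dictionary, such as the vertices of a graph and their sets of
neighbors.

If the sets are disjoint, this is the Boolean version of union-find,
which is well understood. Tarjan~\cite{tarjan} proved an inverse
Ackermann upper bound for union-find, and Fredman and Saks~\cite{fs}
proved a matching cell probe lower bound. Kaplan, Shafrir and
Tarjan~\cite{kst} extended the lower bound to Boolean queries. The
complexity is also known for ordered sets that may be split as well as
merged. Here Iacono and \"Ozkan~\cite{io} support merges, splits and
predecessor searches in $O(\lg n)$ amortized time, matching a lower
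bound that Lai~\cite{lai} derived from dynamic connectivity~\cite{pd}.
That lower bound depends on the splits.

Much less is known for overlapping sets that are only merged. The
standard solution is \emph{small-to-large merging}: store each set in a
hash table, and perform a union by inserting the keys of the smaller
set into the larger. If $n$ keys are created in total, this costs
$O(\lg n)$ expected time per key, and queries take expected constant
time. Brown and Tarjan~\cite{bt} obtained the same update time for
search trees in 1979. Holm et al.~\cite{holm} describe small-to-large
merging of hash tables as the baseline for merging vertices of a
general graph, and they remove the logarithm for contractions in planar
graphs. For general sets with constant time queries, the known bounds
left room for any update time between inverse Ackermann and
logarithmic. We close this gap. Before stating our results, we define
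the problem and review the closest lower bounds.

\subsection{Mergeable Hash Tables in the word-RAM}
Our upper bounds are for the word-RAM with words of $w=\Theta(\lg n)$
bits and the usual constant time arithmetic and bitwise operations. A
key fits in one word.

\begin{definition}
A mergeable hash table maintains an initially empty collection of sets
under the following operations:
\begin{enumerate}
\item $\MakeSet(x)$ creates a new set $\{x\}$. The $i$'th set created
  gets the name $i$.
\item $\Union(A,A')$ replaces the set named $A$ by its union with the
  set named $A'$, and destroys the latter.
\item $\Member(A,x)$ reports whether $x$ belongs to the set named $A$.
\end{enumerate}
\end{definition}

The data structure is given a bound $n$ on the number of $\MakeSet$
operations, which also bounds the number of unions. It has \emph{update
time} $t_u\ge1$ and \emph{query time} $t_q\ge1$ if every fixed sequence
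of operations containing $r$ queries is processed in expected time at
most $nt_u+rt_q$. An insertion into an existing set is a $\MakeSet$
followed by a $\Union$.

\paragraph{Lower Bounds for Buffering.}
To beat small-to-large merging, a set must absorb a batch of keys using
much less than one memory access per key. Insertions at such a rate
have been studied for a single dictionary in external memory. Improving
on Yi and Zhang~\cite{yz}, Verbin and Zhang~\cite{vz} showed that if
insertions cost at most $1-\eps$ block accesses each, then queries cost
$\Omega(\lg_B n)$ for blocks of $B\ge\lg n$ words. Iacono and
P\u{a}tra\c{s}cu~\cite{ip} extended this to a full tradeoff.

In these lower bounds the inserted keys are random and new to the data
structure. The keys absorbed in a union are not new. They have been in
memory for a long time, and the data structure may have prepared them
for the union in any way it likes. To show that a key is expensive in
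\emph{many} of its unions, we have to rule out such preparation.

\subsection{Our Results}
Our main result is the following lower bound.

\begin{theorem}
\label{thm:lower}
Consider a mergeable hash table in the cell probe model with cells of
$w\ge\lg n$ bits. If each query is answered correctly with probability
at least $2/3$, then
$$
t_u=\Omega\left(\frac{\lg n}{t_q^2\lg w}\right).
$$
\end{theorem}

There is no assumption on the space usage, and queries may modify the
memory. Since errors are allowed, the theorem also covers approximate
membership filters. We complement it with a data structure that
improves on small-to-large merging.

\begin{theorem}
\label{thm:upper}
Let $\eps>0$ be a constant. In the word-RAM there are randomized
mergeable hash tables that never err and have:
(1) query time $O(t)$ and update time $O(\lg n/(t\lg\lg n))$, for any
$1\le t\le\lg^{1/2-\eps}n$; or
(2) query time and update time $O(\sqrt{\lg n})$.
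\end{theorem}

For constant query time the two theorems match, and the optimal update
time is $\Theta(\lg n/\lg\lg n)$. Thus small-to-large merging can be
improved by a factor of $\Theta(\lg\lg n)$ and no more. For any query
time $\lg^{o(1)}n$, the optimal update time is $\lg^{1-o(1)}n$.

We do not determine the entire tradeoff, since Theorem~\ref{thm:lower}
and the first part of Theorem~\ref{thm:upper} differ by a factor $t_q$.
The best achievable value of $\max\{t_u,t_q\}$ lies between
$\Omega((\lg n/\lg\lg n)^{1/3})$ and $O(\sqrt{\lg n})$, and we leave
the exponent open.

The lower bound carries over to several other incremental problems.

\begin{corollary}
The bound of Theorem~\ref{thm:lower} holds for each of the following
problems, on sequences with $O(n)$ updates:
\begin{enumerate}
\item Disjoint sets of integers under creation of singletons, merges
  and predecessor queries, without splits.
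\item A graph under edge insertions, merges of two vertices and
  adjacency queries.
\item A graph under insertions of colored vertices and of edges, where
  a query asks if the component of a given vertex contains a given
  color.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first problem, let the $i$'th operation $\MakeSet(x)$ create
the integer $x(n+1)+i$. A set contains $x$ exactly when it has a
largest integer not exceeding $x(n+1)+n$ and this integer exceeds
$x(n+1)$. For the second, use a vertex for each name and each key (our
hard instance has $\lceil\sqrt n\,\rceil$ possible keys). A $\MakeSet$
joins a name to a key, and a $\Union$ merges two names. For the third,
$\MakeSet(x)$ inserts a vertex of color $x$, and a $\Union$ inserts an
edge between the two named vertices.
\end{proof}

\paragraph{Technical Contributions.}
Our lower bound uses several known tools. We look at geometrically
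growing time scales, as in the chronogram method~\cite{fs}. As in the
buffering lower bounds~\cite{yz,vz,ip}, we compare a query for a stored
key with a query for a random key, and use that the former must read a
recently written cell. Published bits are due to P\u{a}tra\c{s}cu and
Thorup~\cite{pt}. From Gr\o nlund and Larsen~\cite{gl} we take the
technique of publishing the popular cells and then showing that few
published bits cannot steer different queries about one item to a
common unpopular cell.

The new part is the treatment of keys that the data structure already
knows. We merge sets of many different ages, which lets us roll the
memory back to a time before some of the keys existed. We then replay
the most recent unions many times with independent choices, and show
that cells prepared in advance can serve only a small fraction of the
queries in these replays.

\section{Lower Bound Proof}
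In the cell probe model, the memory consists of $w$-bit cells with
$w$-bit addresses. A \emph{probe} reads a cell and may overwrite it.
The cost of an operation is its number of probes, and only the memory
is kept between operations. Every operation has free access to its
position in the sequence and to a shared random string, which is
independent of the sequence. We write $[x]=\{1,\dots,x\}$ and assume
throughout that $n$ exceeds a sufficiently large absolute constant. All
$o(1)$ terms tend to zero with $n$, uniformly in the other parameters.

\subsection{Main Ideas}
Let $k$ be a large multiple of $t_q$. Consider a set that absorbs
$w^{\Theta(k)}$ sets of equal size, one after another. We want to show
that this costs $\Omega(1/k)$ probes per key. A key can go through this
$\Theta(\lg n/(k\lg w))$ times before its set becomes too large, which
gives the theorem.

Call the probability that a query for a random key probes a cell the
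\emph{popularity} of the cell. A query makes far fewer than $k$ probes.
Among $k$ well separated values of $m$, there is therefore one for
which cells of popularity near $1/m$ are rarely probed. Look at the
last $m$ keys absorbed. There are far fewer than $m$ cells of higher
popularity, so we can \emph{publish} them without revealing much about
these keys. If the keys were new, a query for one of them would behave
like a query for a random key until it reached an unpopular cell that
was written recently. It must reach such a cell in order to answer
yes. Different keys rarely reach the same unpopular cell, so
$\Omega(m)$ cells were written.

The keys are not new, however. The old memory may contain a hash table
for each absorbed set, and the published cells may name all of these
sets. We therefore draw the absorbed sets at random from $k$
\emph{pools} of geometrically increasing size, where a larger pool is
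refilled less often. A second gap in the popularities gives a pool with
the following property. After publishing a few more cells, we can
simulate most random queries on the memory as it was before the pool
was filled. To this simulation, the keys of the pool are new. A query
for a recently absorbed key of the pool must then reach an unpublished
cell that was written after the filling began.

It remains to show that this cell was written during the recent unions,
and not while the pool was being built. For this we replay the recent
unions with independent random choices, so many times that each key of
the pool is absorbed in about $w^2$ replays. A query does not know
which of the absorbed sets holds its key. We use this to show that even
queries for the same key reach different unpublished cells in different
replays. The earlier writes are common to all replays and number only
$O(w)$ per key, so each replay must do most of its own writing.

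The argument counts the keys of only one of the $k$ pools. This is the
source of the second factor $t_q$ in Theorem~\ref{thm:lower}.

\subsection{Deriving the Lower Bound}
We first define a random sequence of operations, depending on an
integer $k\ge1$. Let
$$
b=w^5,\qquad \beta=b^2,\qquad K=\beta^{k+1},\qquad
s_\ell=k(kK)^\ell,\qquad U=\lceil\sqrt n\,\rceil .
$$
Let $P$ be the largest integer with $(kK)^{P+1}\le n^{1/4}$, and assume
for now that $P\ge1$. Then $P=\Theta(\lg n/(k\lg w))$ and $k,P\le w$.
Let $N$ be the largest multiple of $K$ with $Ns_P\le n$, and put
$n'=Ns_P$. Since $Ks_P\le n^{1/4}$, we have
$$
n/2\le n'\le n,\qquad N\ge U,\qquad s_P/U=o(1).
$$

\paragraph{The Hard Sequence.}
The \emph{weight} of a set is the number of $\MakeSet$ operations that
have contributed to it. We define a procedure $\textsc{Build}(\ell)$
that produces $N$ sets of weight $s_\ell$. The hard sequence is one
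call of $\textsc{Build}(P)$.

$\textsc{Build}(0)$ produces each of its sets by $k$ $\MakeSet$
operations and $k-1$ unions. The keys are independent and uniform in
$[U]$.

For $\ell\ge1$, $\textsc{Build}(\ell)$ keeps $k$ initially empty
\emph{pools} of sets and executes $N$ \emph{blocks}. Before each block,
every empty pool $j\in[k]$ is \emph{refilled} with the $\beta^jN$ sets
produced by $\beta^j$ new calls of $\textsc{Build}(\ell-1)$. A block
produces one set, its \emph{accumulator}, in $K$ \emph{steps}. A step
does the following:
\begin{enumerate}
\item For $j=1,\dots,k$, draw a uniformly random set from pool $j$,
  remove it from the pool and unite it with the accumulator. The very
  first set drawn in the block becomes the accumulator and keeps its
  name.
\item Ask $s_{\ell-1}/k$ queries on the accumulator, with independent
  keys uniform in $[U]$.
\end{enumerate}

A refill of pool $j$ lasts for $\beta^jN$ steps. This is a multiple of
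$K$ and a divisor of $KN$. Hence pools run empty only at the end of a
block, and all pools are empty when the call returns. We say that the
blocks, steps and queries above have \emph{level} $\ell$. No refill
takes place inside a block, so the blocks of all levels occupy disjoint
intervals of time. The whole sequence has $n'$ $\MakeSet$ operations,
and level $\ell$ has $n'/(ks_{\ell-1})$ steps and $n'/k^2$ queries.

We view a draw as a uniform index into the current list of sets of a
pool. The draws, the keys and the query keys are then mutually
independent. The type of the operation at each position of the sequence
is not random. Our main lemma says that the sequence is expensive.

\begin{lemma}
\label{lem:main}
Let $\delta=1/240$ and assume $P\ge1$. A data structure that answers
each query correctly with probability at least $2/3$ makes at least
$\delta Pn'/k$ probes in expectation on the hard sequence.
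\end{lemma}

The proof occupies Sections~\ref{sec:scales}--\ref{sec:apart}. To
derive Theorem~\ref{thm:lower}, set $k=\lceil2t_q/\delta\rceil$. If
$P<1$, then $\lg n=O(t_q\lg w)$ and the theorem follows from $t_u\ge1$.
Otherwise Lemma~\ref{lem:main} gives
$$
\frac{\delta Pn'}{k}\le nt_u+\frac{Pn'}{k^2}\,t_q
\le nt_u+\frac{\delta Pn'}{2k}.
$$
Therefore $t_u\ge\delta P/(4k)=\Omega(\lg n/(t_q^2\lg w))$.

\subsection{Choosing Two Scales}
\label{sec:scales}
Assume for contradiction that a data structure violates
Lemma~\ref{lem:main}. Then there is a level $\ell\in[P]$ whose blocks
make fewer than $\delta n'/k$ probes in expectation. Fix this level and
write $s=s_{\ell-1}$. On average, a step of level $\ell$ has expected
cost less than $\delta s$, and a query of level $\ell$ has expected
cost less than $\delta k$.

Consider a position of the sequence holding a query of level $\ell$,
and two indices $i,j\in[k]$. Put
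$$
R=\beta^i,\qquad m=Rs,\qquad C=\beta^jNs .
$$
Thus $C$ is the total weight of a full pool $j$, and $m$ is the weight
drawn from it in $R$ steps. We associate two intervals of time with the
query:
\begin{itemize}
\item The \emph{era} runs from the start of the most recent refill of
  pool $j$ to the end of the block that empties this pool.
\item The \emph{window} consists of the $R-1$ steps before the step of
  the query, and the part of that step before the query. If the block
  does not have that many earlier steps, the window starts at the
  beginning of the block.
\end{itemize}

The \emph{past} $\Pi$ consists of the random string and all random
choices of the sequence before the window. The \emph{continuation} $F$
consists of the draws and query keys inside the window. They are
independent, and together they determine the memory just before the
query. For $y\in[U]$, the \emph{real query for $y$} is the execution of
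$\Member(A,y)$ at this position and on this memory, where $A$ is the
accumulator. For a cell $c$ define
$$
\mu(c)=\Pr_{y\in[U]}[\text{the real query for $y$ probes $c$}\mid\Pi,F],
\qquad
\eta(c)=\E[\mu(c)\mid\Pi].
$$

\begin{definition}
A cell $c$ is \emph{locally heavy} if $\mu(c)>b/m$, \emph{locally
light} if $\mu(c)\le1/(bm)$, and \emph{locally medium} otherwise. It is
\emph{globally heavy} if $\eta(c)>b/C$, \emph{globally light} if
$\eta(c)\le1/(bC)$, and \emph{globally medium} otherwise.
\end{definition}

Note that the global classification depends only on the past.

\begin{lemma}
\label{lem:scales}
Let $\gamma=12\delta=1/20$. We can choose the query, $i$ and $j$ such
that the window does not contain the first step of its block, pool $j$
is at least half full when the window starts, and:
\begin{enumerate}
\item The expected number of probes of the query is at most $\gamma k$.
\item The expected number of probes in the window is at most
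  $\gamma m$.
\item The expected number of probes in the era is at most $\gamma wC$.
\item $\E\sum_{c\text{ locally medium}}\mu(c)\le\gamma$.
\item $\E\sum_{c\text{ globally medium}}\eta(c)\le\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a query position of level $\ell$, and $i$ and $j$, uniformly and
independently. Divide the five expectations by $k$, $m$, $wC$, $1$ and
$1$ respectively. We show that each ratio has mean less than $\delta$.

We noted this above for the first ratio. For the second, fix $i$. The
window lies within the step of the query and the at most $R-1$
preceding steps of its block. Each step belongs to at most $R$ such
groups of steps, and all steps contain equally many queries. The mean
cost of the window is thus less than $R\delta s=\delta m$.

For the third, fix $j$. Pool $j$ has $n'/(kC)$ eras at level $\ell$.
They are disjoint and contain equally many queries of level $\ell$. The
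whole sequence has expected cost less than $\delta Pn'/k$, so the mean
cost of the era is less than $\delta PC\le\delta wC$.

For the last two, both $\E\sum_c\mu(c)$ and $\E\sum_c\eta(c)$ are at
most the expected cost of the query. The function $\mu$ does not depend
on $i$. Since $\beta=b^2$, a cell is locally medium for at most one
$i$. Likewise $\eta$ does not depend on $j$, and for fixed $i$ a cell
is globally medium for at most one $j$. Both means are therefore less
than $\delta k/k=\delta$.

The window contains (part of) the first step of its block with
probability at most $\beta^k/K=1/\beta$. Pool $j$ is at least half full
at the start of the step of the query, and hence at the start of the
window, with probability at least $1/2$. So the two requirements on the
window and the pool hold with probability at least
$1/2-1/\beta\ge5/12$. Conditioned on them, the sum of the five ratios
has mean less than $12\delta$. Some choice then makes each ratio at
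most $\gamma$.
\end{proof}

We fix this choice from now on. The window draws exactly $R$ sets from
pool $j$, and they form a uniform $R$-subset of the sets in the pool at
the start of the window.

Let $\nu\in[C/2,C]$ be the total weight of the latter sets. Number the
$\MakeSet$ operations that contributed to them by $e=1,\dots,\nu$, and
let $X=(x_1,\dots,x_\nu)$ be their keys. We say that a continuation
\emph{absorbs} $e$ if it draws the set to which operation $e$
contributed. Every continuation absorbs exactly $m$ indices.

Let $Y$ consist of everything in $\Pi$ except the values $X$. The draws
determine which operations are numbered, and the draws are independent
of the keys. Hence $X$ is uniform in $[U]^\nu$ given $Y$. The numbered
operations all take place inside the era, so $Y$ determines the memory
at the start of the era. It also determines the name of the
accumulator, which was drawn before the window.

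\paragraph{Publishing Cells.}
Let $Z_0$ list the addresses of the globally heavy cells, with their
contents at the start of the window. This is a function of $\Pi$. Let
$Z_F$ list the addresses of the locally heavy cells, with their
contents at the end of the window. This is a function of $(\Pi,F)$.

The \emph{simulated memory} is the memory at the start of the era,
overwritten first by $Z_0$ and then by $Z_F$. The \emph{simulated query
for $y$} runs the query algorithm on a private copy of the simulated
memory, and is stopped if it attempts more than $k$ probes. Let
$\In_F(y)$ be the set of cells that it probes outside $Z_F$. Let
$\Out_F(y)\subseteq\In_F(y)$ be the set of cells that it probes outside
both $Z_F$ and $Z_0$. Both sets have at most $k$ cells. The simulated
query and the two sets are determined by $Y$, $Z_0$, $Z_F$ and $y$.

\subsection{Replaying the Window}
\label{sec:replay}
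Let $G=w^2$ and $M=GC/m$, which is an integer since $R$ divides $N$.
Draw one past $\Pi$ and $M$ independent continuations $F_1,\dots,F_M$.
We call $(\Pi,F_a)$ the $a$'th \emph{replay} and write $Z_a$, $\In_a$
and $\Out_a$ for $Z_{F_a}$, $\In_{F_a}$ and $\Out_{F_a}$. A \emph{pair}
is a tuple $(a,e)$ such that replay $a$ absorbs $e$. There are exactly
$Mm=GC$ pairs.

\begin{definition}
\label{def:clean}
A key $y\in[U]$ is \emph{clean} for the pair $(a,e)$ if:
\begin{enumerate}
\item In replay $a$, the simulated query for $y$ finishes and answers
  no.
\item $\In_a(y)\cap\In_a(x_{e'})=\emptyset$ for every pair $(a,e')$
  with $e'<e$.
\item $\Out_a(y)\cap\Out_{a'}(x_{e'})=\emptyset$ for every pair
  $(a',e')$ with $a'\ne a$ and $e'<e$.
\item $\Out_a(y)\cap\Out_{a'}(y)=\emptyset$ for every pair $(a',e)$
  with $a'\ne a$.
\end{enumerate}
The pair $(a,e)$ is \emph{clean} if its own key $x_e$ is clean for it.
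\end{definition}

For a clean pair, the simulation overlooks a key that is in the
accumulator, and it does so on cells that other clean pairs do not use.
The next lemma says that this is common.

\begin{lemma}
\label{lem:pairs}
The expected number of clean pairs is at least $(2/3-3\gamma-o(1))GC$.
\end{lemma}

We prove it in Section~\ref{sec:hide}. Here we use it to finish the
proof of Lemma~\ref{lem:main}.

Call a pair $(a,e)$ \emph{successful} if it is clean and the real query
for $x_e$ in replay $a$ answers yes. Yes is the correct answer. The
operations of all replays, and hence the pairs and their keys, are
independent of the random string. The expected number of pairs with a
wrong real answer is thus at most $GC/3$. By Lemma~\ref{lem:pairs},
\begin{equation}
\label{eq:many}
\E[\text{number of successful pairs}]\ge(1/3-3\gamma-o(1))GC .
\end{equation}

Let $\Wr_a$ be the set of cells probed in the window of replay $a$. Let
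$\Wr_0$ be the set of cells probed from the start of the era to the
start of the window; this set is common to all replays.

Consider a successful pair $(a,e)$. The real and the simulated query
for $x_e$ give different answers. So the simulated query probes a cell
$c$ whose contents differ between the simulated memory and the real
memory at the end of the window. This cell is not in $Z_a$, and hence
$c\in\In_a(x_e)$. There are two cases:
\begin{itemize}
\item If $c\in\Wr_a$, we charge the pair to $c$ as an element of
  $\Wr_a$.
\item Otherwise $c$ has the same contents at both ends of the window.
  Then $c$ is not in $Z_0$, since $Z_0$ would have supplied these
  contents. So $c\in\Out_a(x_e)$, and its simulated contents are those
  from the start of the era. It follows that $c\in\Wr_0$, and we charge
  the pair to $c$ as an element of $\Wr_0$.
\end{itemize}

No element of $\Wr_a$ is charged twice, by condition 2 of
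Definition~\ref{def:clean} for the pair with the larger index. No
element of $\Wr_0$ is charged twice either. For two pairs in the same
replay this is again condition 2. For two pairs in different replays it
is condition 3 if the indices differ, and condition 4 if they are
equal. By Lemma~\ref{lem:scales},
$$
\E[\text{number of successful pairs}]
\le\sum_{a=1}^M\E|\Wr_a|+\E|\Wr_0|
\le\gamma Mm+\gamma wC=(\gamma+o(1))GC .
$$
With~\eqref{eq:many} this gives $1/3\le4\gamma+o(1)=1/5+o(1)$. The
contradiction proves Lemma~\ref{lem:main}.

\subsection{Hiding the Keys}
\label{sec:hide}
We prove Lemma~\ref{lem:pairs} by showing that the published cells say
too little about $X$ to distinguish $x_e$ from a random key. For a
random key we have the following bound, proved in
Section~\ref{sec:apart}.

\begin{lemma}
\label{lem:random}
Let $e$ be uniform among the $m$ indices absorbed by replay $1$, and
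let $y\in[U]$ be uniform and independent of everything else. Then $y$
is clean for $(1,e)$ with probability at least $2/3-3\gamma-o(1)$.
\end{lemma}

For $e\in[\nu]$ and $y\in[U]$, let $f_e(y)$ be the number of pairs
$(a,e)$ for which $y$ is clean. The number of clean pairs is
$\sum_ef_e(x_e)$. The replays are symmetric, so for an independent
uniform $y$, Lemma~\ref{lem:random} gives
\begin{equation}
\label{eq:random}
\E\sum_ef_e(y)\ge(2/3-3\gamma-o(1))GC .
\end{equation}

\paragraph{The Published Information.}
Let $V=(Z_0,Z_1,\dots,Z_M)$. A replay has at most $(m/b)\sum_c\mu(c)$
locally heavy cells, which is at most $\gamma km/b$ in expectation. In
the same way, the expected number of globally heavy cells is at most
$\gamma kC/b$. A list of cells has a prefix-free encoding with $2w+1$
bits per cell and one final bit. Using $k\le w$ and $m,C\ge b$, we get
the entropy bounds $H(Z_a)\le w^2m/b$ and $H(Z_0)\le w^2C/b$. Hence
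$$
H(V)\le(G+1)w^2C/b\le2C/w .
$$
Define
$$
T_e=(Y,F_1,\dots,F_M,V,x_1,\dots,x_{e-1}).
$$
Let $\Delta_e$ be $\lg U$ minus the entropy of the conditional
distribution of $x_e$ given the value of $T_e$. Since $X$ is uniform
given $(Y,F_1,\dots,F_M)$, the chain rule yields
\begin{equation}
\label{eq:info}
\sum_e\E\Delta_e=I(X;V\mid Y,F_1,\dots,F_M)\le H(V)\le2C/w .
\end{equation}

\paragraph{Replacing a Key.}
The value of $T_e$ determines the pairs and all simulated queries of
all replays. Apart from these, Definition~\ref{def:clean} refers only
to keys $x_{e'}$ with $e'<e$. Thus $T_e$ determines the function $f_e$.
It also determines the number $D_e$ of replays that absorb $e$, and we
have $0\le f_e\le D_e$. By Pinsker's inequality, the conditional
distribution of $x_e$ is within total variation distance
$\sqrt{\Delta_e}$ of uniform. Therefore
$$
\E[f_e(y)-f_e(x_e)\mid T_e]\le D_e\sqrt{\Delta_e}.
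$$
The variable $D_e$ is binomial with mean $\lambda=Mm/\nu=GC/\nu\le2G$.
So $\sum_e\E D_e^2\le\nu\lambda(\lambda+1)\le3G^2C$. By Cauchy--Schwarz
and~\eqref{eq:info},
$$
\E\sum_ef_e(y)-\E\sum_ef_e(x_e)\le\sqrt{3G^2C}\cdot\sqrt{2C/w}
=GC\sqrt{6/w}.
$$
Together with~\eqref{eq:random}, this proves Lemma~\ref{lem:pairs}.

\subsection{Keeping Queries Apart}
\label{sec:apart}
It remains to prove Lemma~\ref{lem:random}. In this section, the real
query, the function $\mu$ and the local classification of cells all
refer to replay $1$. We first identify keys on which the simulation is
faithful.

\begin{definition}
A key $y$ is \emph{tame} if the real query for $y$ answers no, makes at
most $k$ probes, and probes no cell of the following four kinds:
locally medium cells, globally medium cells, locally light cells of
$\Wr_1$, and globally light cells of $\Wr_0$.
\end{definition}

\begin{lemma}
\label{lem:tame}
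A uniform key $y$ is tame with probability at least $2/3-3\gamma-o(1)$.
If $y$ is tame, then the simulated query for $y$ in replay $1$
coincides with the real query, all cells of $\In_1(y)$ are locally
light, and all cells of $\Out_1(y)$ are globally light.
\end{lemma}

\begin{proof}
The accumulator holds at most $s_P$ keys, so the real query answers yes
with probability at most $1/3+s_P/U$. By Lemma~\ref{lem:scales} and
Markov's inequality, it makes more than $k$ probes with probability at
most $\gamma$.

Given $(\Pi,F_1)$, the query probes a cell $c$ with probability
$\mu(c)$. It thus probes a locally medium cell with probability at most
$\gamma$, and a locally light cell of $\Wr_1$ with probability at most
$\E|\Wr_1|/(bm)\le\gamma/b$.

Given only $\Pi$, it probes $c$ with probability $\eta(c)$, and $\Pi$
determines $\Wr_0$. It thus probes a globally medium cell with
probability at most $\gamma$, and a globally light cell of $\Wr_0$ with
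probability at most $\E|\Wr_0|/(bC)\le\gamma w/b$. A union bound gives
the first claim.

Now let $y$ be tame and let $c$ be a cell probed by its real query. If
$c$ is locally heavy, then $Z_1$ gives its true contents. Otherwise $c$
is locally light and was not touched in the window. If $c$ is then
globally heavy, $Z_0$ gives its true contents. Otherwise $c$ is also
globally light and has not been touched since the start of the era. In
each case the simulated memory is correct at $c$, so the two executions
coincide. The last two claims follow from the same case distinction.
\end{proof}

A tame key satisfies condition 1 of Definition~\ref{def:clean}. For
each of the other conditions, we bound the probability that $y$ is tame
and violates it.

\paragraph{Other Keys in the Same Replay.}
The union of the sets $\In_1(x_{e'})$ over all pairs $(1,e')$ has at
most $mk$ cells and is determined by $(\Pi,F_1)$. If a tame $y$
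violates condition 2, its real query probes a locally light cell of
this union. This has probability at most $mk/(bm)=k/b$.

\paragraph{Other Keys in Other Replays.}
The union of the sets $\Out_{a'}(x_{e'})$ over all pairs with $a'\ne1$
has at most $GCk$ cells and is determined by $(\Pi,F_2,\dots,F_M)$.
Condition on these variables. They are independent of $(F_1,y)$, so the
real query for $y$ still probes each cell $c$ with probability
$\eta(c)$. If a tame $y$ violates condition 3, its real query probes a
globally light cell of the union. This has probability at most
$GCk/(bC)=Gk/b$.

\paragraph{The Same Key in Other Replays.}
Fix $\Pi$ and $y$. For a continuation $F$, let $J(F)$ be the collection
of $R$ sets that it draws from pool $j$. For a cell $c$ and a set $S$
that is in the pool at the start of the window, define
$$
p(c,S)=\Pr_F[\,c\in\Out_F(y)\mid S\in J(F)\,].
$$
Then $\sum_cp(c,S)\le k$ for every $S$. Let $\bar p(c)$ be the average
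of $p(c,S)$ over all sets in the pool, and let $p_1(c)$ be the average
over $S\in J(F_1)$.

Condition on $F_1$ and $e$, and let $S$ be the set to which $e$
contributed. Each other replay draws $S$ with probability $m/\nu$, and
$Mm/\nu\le2G$. By a union bound over replays and cells, condition 4
fails with probability at most $2G\sum_{c\in\Out_1(y)}p(c,S)$. Given
$F_1$, the set $S$ is uniform in $J(F_1)$, and it is determined whether
$y$ is tame. The probability that $y$ is tame and violates condition 4
is therefore at most
\begin{equation}
\label{eq:same}
2G\cdot\E_{F_1}\Big[\mathbf 1_{y\text{ tame}}
\sum_{c\in\Out_1(y)}\bar p(c)\Big]
+2G\cdot\E_{F_1}\Big[\sum_{c\in\Out_1(y)}|p_1(c)-\bar p(c)|\Big].
\end{equation}

For the first term, recall that $\eta(c)$ is the average over the $U$
keys of the probability, over $F_1$, that the real query probes $c$.
For our fixed $y$ this probability is thus at most $U\eta(c)$. If $c$
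is globally light, it is at most $U/(bC)\le1/b$, because $C\ge N\ge U$.
By Lemma~\ref{lem:tame} and $\sum_c\bar p(c)\le k$, the first
expectation in~\eqref{eq:same} is at most $k/b$.

For the second term, $p_1(c)$ is the mean of $R$ samples drawn without
replacement from a population with mean $\bar p(c)$. Its variance is at
most $1/R$ times the variance of the population. The values lie in
$[0,1]$, so the latter is at most $\bar p(c)$. Summing over cells gives
$$
\E_{F_1}\sum_c(p_1(c)-\bar p(c))^2\le k/R .
$$
Since $|\Out_1(y)|\le k$, Cauchy--Schwarz bounds the second expectation
in~\eqref{eq:same} by $\sqrt k\cdot\sqrt{k/R}\le k/b$, where we used
$R\ge\beta=b^2$. So~\eqref{eq:same} is at most $4Gk/b$ for every $\Pi$
and $y$.

\paragraph{Summing Up.}
The probability that $y$ is tame but not clean for $(1,e)$ is at most
$(5G+1)k/b=O(1/w^2)$. With Lemma~\ref{lem:tame}, this proves
Lemma~\ref{lem:random} and completes the proof of
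Theorem~\ref{thm:lower}.

\section{Upper Bound Proof}

\subsection{Main Ideas}
We move a key to a new hash table only about once for every factor
$2^d$ by which its set grows. In between, a set consists of $O(2^d)$
separate hash tables and an index that tells a query which of them to
search. The index needs only $O(d)$ bits per key, so indexes can be
merged with $\Theta((\lg n)/d)$ keys per word operation. A set may keep
several indexes of different sizes, which lets it absorb small sets
without rewriting its largest index each time.

The ingredients are known. Iacono and P\u{a}tra\c{s}cu~\cite{ip}
replace keys by short hash codes with short back pointers. Bender et
al.~\cite{bender} merge filters while moving hash bits from the stored
items into the bucket number. Chan and P\u{a}tra\c{s}cu~\cite{cp}
process $\sqrt{\lg n}$ levels at a time on packed short records. The
merging rule is a form of the logarithmic method of Bentley and
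Saxe~\cite{bs}. We combine them so that the analysis holds for every
order of unions.

\subsection{Deriving the Upper Bound}

\begin{lemma}
\label{lem:upper}
Let $d$ be an integer with $\lg w\le d\le(\lg n)/20$ and let $B\ge2$ be
a power of two. There is a mergeable hash table that never errs and has
update time $O((\lg n)/d+Bd)$ and query time $O(1+d/\lg B)$.
\end{lemma}

For part (1) of Theorem~\ref{thm:upper}, take $d=\lceil t\lg w\rceil$
and $B=\Theta(\lg^\eps n)$. The query time is $O(t)$. We have
$Bd=O(\sqrt{\lg n}\lg\lg n)$, which is dominated by $(\lg n)/d$. For
part (2), take $d=\lceil\sqrt{\lg n}\,\rceil$ and $B=2$. The next two
subsections prove the lemma.

\subsection{Building the Index}
\label{sec:index}
By a \emph{table} we mean an ordinary linear space hash table, with
expected constant lookup time and expected amortized constant insertion
time. A set has \emph{generation} $g$ if its weight lies in
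$[2^{gd},2^{(g+1)d})$. In this subsection we fix $g\ge1$, write
$W=2^{gd}$, and show how to index up to $2^{d+1}$ tables that each hold
at most $W$ keys and no longer change.

Let $\kappa$ be the largest power of two with $5d\kappa\le(\lg n)/4$.
Then $\kappa=\Theta((\lg n)/d)$ and $\kappa\le2^d\le W$. Choose a hash
function $h_g$ with $\lg(W/\kappa)+2d+1$ output bits from a pairwise
independent family with constant evaluation time~\cite{dietz}. It is
independent of the randomness of the tables. The \emph{tag} of a key
$x$ consists of the last $2d+1$ bits of $h_g(x)$.

An \emph{item} is a tag together with a table number of $d+1$ bits, so
it has at most $5d$ bits. A \emph{chunk} is a word that holds up to
$\kappa$ items and their count. We can do each of the following to a
chunk in constant time: add a given offset to all table numbers, split
the items according to a given bit of the tag, and extract the items
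with a given tag. Indeed, the arguments have at most
$(\lg n)/4+3d+O(\lg\lg n)\le(\lg n)/2$ bits, so all results can be
precomputed in $o(n)$ time. We store a list of items as a list of
chunks in which all but the last are full. The items of a chunk can be
appended to such a list in constant time using shifts.

\begin{definition}
A \emph{run} of size $z\le2^{d+1}$ consists of an array of pointers to
$z$ tables and an array of $2^{\lceil\lg z\rceil}W/\kappa$ buckets,
each holding a list of items. For every key $x$ in table number $i$,
the run has an item with the tag of $x$ and the number $i$. The item is
in the bucket given by the first $\lg(W/\kappa)+\lceil\lg z\rceil$ bits
of $h_g(x)$.
\end{definition}

Apart from its tables, a run occupies $O(zW/\kappa)$ words.

\begin{lemma}
\label{lem:run}
A run of size $1$ can be built in $O(W)$ time. Two runs of sizes
$z\le z'$ with $z+z'\le2^{d+1}$ can be merged in $O(z'W/\kappa)$ time.
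Whether a key belongs to some table of a run can be decided in expected
constant time.
\end{lemma}

\begin{proof}
To build a run of size $1$, hash each key and append its item to its
bucket.

To merge, first bring both runs to the number of buckets required for
size $z+z'$. A run with $2^iW/\kappa$ buckets and at most $2^iW$ items
can double its number of buckets in $O(2^iW/\kappa)$ time, by splitting
each list according to bit $i+1$ of the tags. These costs form a
geometric series with sum $O(z'W/\kappa)$. Then add $z'$ to the table
numbers of the smaller run, append its pointers to those of the larger
run, and concatenate corresponding buckets.

To search for $x$, scan its bucket one chunk at a time. For each item
with the tag of $x$, look up $x$ in the indicated table, and stop at
the first success. The answer is always correct. The run has at most
$zW$ items. By pairwise independence, the expected number of items in
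the bucket that stem from keys other than $x$ is at most $\kappa$. The
expected number of these that also have the tag of $x$ is at most
$z\kappa/2^{2d+1}\le1$. Every scanned chunk except the last is full and
contains only items of other keys. The expected time is thus constant,
even if $x$ or other keys occur in many tables.
\end{proof}

\subsection{Performing Unions}
A set of generation $0$ is a single table. A set of generation $g\ge1$
consists of one \emph{open} table and a number of \emph{sealed} tables.
The sealed tables are partitioned among its runs. The \emph{rank} of a
run of size $z$ is $\lfloor\lg_Bz\rfloor$. Whenever two runs of a set
have the same rank, we merge them.

To \emph{seal} the open table, we build a run of size $1$ for it and
start a new, empty open table. To \emph{add} a key to the set, we
insert it in the open table, and seal that table if it has now received
$W=2^{gd}$ additions.

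Consider a union whose result has generation $g$. There are four cases:
\begin{enumerate}
\item If $g=0$, insert the keys of the lighter set into the table of
  the heavier.
\item If $g\ge1$ and neither set has generation $g$, create an empty
  structure of generation $g$ and add the keys of both sets to it.
\item If $g\ge1$ and exactly one set has generation $g$, add the keys
  of the other set to it.
\item If $g\ge1$ and both sets have generation $g$, seal the open table
  of one of them and hand all of its runs to the other.
\end{enumerate}
In the first three cases, the sets whose keys were copied are
discarded. Each key stored in a table is a copy of the key of a
distinct $\MakeSet$ operation. The key of one such operation is added
at most once per generation, namely when its set enters that
generation.

\paragraph{The Number of Tables.}
Consider a set of generation $g\ge1$ and weight $\omega$. At most
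$\omega/W$ of its tables were sealed after $W$ additions. Each of the
other sealed tables stems from a union of case 4 in generation $g$.
These unions have joined structures created in case 2, each of which
started with weight at least $W$. So there were fewer than $\omega/W$
of them. The set has fewer than $2\omega/W<2^{d+1}$ sealed tables, as
Section~\ref{sec:index} requires. The same count shows that at most
$2n/W$ tables are ever sealed in generation $g$.

\paragraph{Query Time.}
A query searches the open table and every run. The runs have distinct
ranks, so there are at most $1+(d+1)/\lg B$ of them. By
Lemma~\ref{lem:run}, the expected query time is $O(1+d/\lg B)$.

\paragraph{Update Time.}
In case 1, a key moves only when the weight of its set at least
doubles, so this case costs $O(nd)$ in total.

Now fix a generation $g\ge1$. The additions cost $O(n)$ in expectation.
Sealing costs $O(W)$ per table. There are fewer merges of runs than
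sealed tables, and maintaining the list of $O(d)$ runs of a set costs
$O(d)=O(W)$ for each sealing or merge.

When runs of sizes $z\le z'$ are merged, they have the same rank and
hence $z'<Bz$. By Lemma~\ref{lem:run}, we can pay for the merge by
charging $O(BW/\kappa)$ to each table of the smaller run. The size of
the run containing a charged table at least doubles, so a table is
charged at most $d+1$ times. The total cost of the generation is
$$
O(n)+\frac{2n}{W}\cdot O\left(W+\frac{dBW}{\kappa}\right)
=O\left(n+\frac{nBd^2}{\lg n}\right).
$$
There are at most $(\lg n)/d$ generations $g\ge1$. All updates together
therefore take $O(n(\lg n)/d+nBd)$ expected time, which proves
Lemma~\ref{lem:upper}.

\end{document}
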